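# Stable commutator length is rational in closed surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stable commutator length in the fundamental group of a closed hyperbolic surface is piecewise rational linear, is realized by extremal surfaces, and can be computed exactly. The same follows for all closed hyperbolic 2-orbifolds. The main new ingredient is a dimension gap: the coboundary of a nontrivial quasimorphism of defect at most 1 cannot be close to the orientation cocycle on a set of nearly full exponential growth.

## 1. Introduction

Calegari [C2] proved that stable commutator length (scl) in a free group is rational and computable. Whether this holds for closed surface groups is a central open question in the subject; see the introductions of [FM] and [M]. The best previous results are the following.

- Rationality, computability and extremal surfaces are known for chains that **do not fill** the surface (Calegari [C1, Example 4.51]; Forester–Malestein [FM]).
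- Every null-homologous curve rationally bounds an immersed surface that is optimal in its own relative homology class (Calegari [C3]). This does not determine scl.
- Rationality is known for certain graphs of groups whose vertex groups have vanishing scl (Chen [Ch]). It fails for some finitely presented groups (Zhuang [Z]).
- Hyperbolic 2-orbifold groups have a uniform spectral gap (Chen–Heuer [CH]).

We settle the question for all chains. Let $B_1^H(G)$ be the space of null-homologous real 1-chains modulo the relations $g^n=ng$ and $hgh^{-1}=g$. On this space scl is a seminorm.

**Theorem A.** *Let $G$ be the fundamental group of a closed orientable surface $S$ of genus at least 2.*

1. *On every finite-dimensional rational subspace of $B_1^H(G)$, scl is piecewise rational linear, with finitely many pieces. In particular, $\operatorname{scl}(g)\in\mathbb Q$ for all $g\in[G,G]$.*
2. *Every nonzero rational class in $B_1^H(G)$ is represented by a chain that has an extremal surface.*
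3. *There is an algorithm that computes the exact scl of any rational chain.*

**Corollary B.** *The same holds for the fundamental group of every closed hyperbolic 2-orbifold, orientable or not. This includes all cocompact Fuchsian groups and all cocompact hyperbolic triangle groups.*

The remaining compact 2-orbifold groups are virtually free or virtually abelian. With [C2], it follows that scl is piecewise rational linear for every compact 2-orbifold.

**Outline.** We express scl as an infinite linear program whose variables are triangles in $\mathbb H^2$, and show that triangles of bounded size suffice. A nearly optimal surface can be made an immersion away from its boundary. Suppose that a definite proportion of it lies far from the boundary. Shooting geodesics from a deep point produces very many boundary points, whose cyclic order in the surface matches their cyclic order in $\mathbb H^2$. An optimal dual solution must nearly agree with the orientation cocycle on such a set. Theorem 2.1 shows that this is impossible.

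**Conventions.** Give $S$ the hyperbolic metric of the regular polygon, so that $G<H=\mathrm{PSL}_2(\mathbb R)$. Word length refers to the standard generators, which give a basis of $H_1(G)$. Fix a geodesic simplicial triangulation $\mathcal T$ of $S$. The letter $C$ denotes computable positive constants depending only on these data; subscripts indicate further dependence.

Let $c=\sum t_ig_i$ be null-homologous, with rational $t_i\ge0$. An *admissible surface of degree $n$* is a map $\Sigma\to S$ from a compact oriented surface whose boundary covers loops representing the $g_i$, preserving orientation, with total degrees $nt_i$. By [C1, Propositions 2.13 and 2.74],
$$\operatorname{scl}(c)=\inf_\Sigma \frac{-\chi^-(\Sigma)}{2n},$$
where $\chi^-$ ignores discs and spheres. A surface attaining the infimum is *extremal*.

If $c$ is a null-homologous sum of words of total length $L$, then
$$\operatorname{scl}(c)\le L/2. \tag{1}$$
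Indeed, each word cobounds a planar surface with its letters, and the sum of all the letters is zero in $B_1^H(G)$.

A *unit cochain* on a $G$-set $V$ is a $G$-invariant antisymmetric function $\psi:V^2\to\mathbb R$ with $|\delta\psi|\le1$, where
$$\delta\psi(x,y,z)=\psi(x,y)+\psi(y,z)+\psi(z,x).$$
Triangulating a polygon gives
$$\Big|\sum_{i\in\mathbb Z/j}\psi(x_i,x_{i+1})\Big|\le j-2\qquad(j\ge2). \tag{2}$$
We evaluate cochains on probability measures by multilinearity.

## 2. A dimension gap

**Theorem 2.1.** *For each $m\ge1$ there is a computable $\varepsilon\in(0,1/10)$ with the following property. Let $x_0,o\in\mathbb H^2$ and $T\ge1/\varepsilon$. Let $Z\subset G$ satisfy $|Z|\ge e^{(1-\varepsilon)T}$, and suppose that the points $zx_0$, $z\in Z$, lie in distinct directions from $o$, at distances in $[T/2,T]$.*

*Let $\psi$ be a unit cochain on $G$ with $\delta\psi\ge1-\varepsilon$ on every triple in $Z$ that is counterclockwise as seen from $o$. Then there is a homomorphism $\omega:G\to\mathbb R$ with $|\psi(1,x)-\omega(x)|\le3$ for all $x$ of word length at most $m$.*

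We identify $z\in G$ with $zx_0$ whenever a point is needed.

### 2.1. An entropy estimate

Put $u(p,q)=1/\cosh d(p,q)$. In either variable,
$$|\nabla u|\le u,\qquad \Delta u=-2u^3.$$
The next lemma is a form of the familiar principle that small entropy gives approximate invariance (compare [KV]).

**Lemma 2.2.** *Let $E$ be a subset of a $G$-orbit in $\mathbb H^2$ with $|E|\ge e^{(1-\varepsilon)T}$, whose points are at distances in $[T/2,T]$ from a point $x$. Put $f=\sum_{y\in E}u(\cdot,y)$ and $v=u(\cdot,x)$. Then*
$$\int_{\mathbb H^2}v|\nabla f|\le\varepsilon_1\int_{\mathbb H^2}vf,\qquad \varepsilon_1=C\sqrt{\varepsilon\log(1/\varepsilon)}.$$

*Proof.* The distances from any point to $E$ lie in an interval of length $2T$. Each unit interval of distances contributes at most $C$ to $f$. So we may choose $\Lambda=CT$ with $f\le\Lambda/e$ everywhere. Also $f(x)\ge e^{-\varepsilon T}$.

Let $F=f\log(\Lambda/f)$. Since $\Delta f\le0$,
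$$\Delta F=(\log(\Lambda/f)-1)\Delta f-\frac{|\nabla f|^2}{f}\le-\frac{|\nabla f|^2}{f}.$$
Apply Green's formula on $B(x,r)$. The boundary terms are $O(re^{-r})$, so letting $r\to\infty$ gives
$$\int v\frac{|\nabla f|^2}{f}\le-\int F\Delta v=2\int Fv^3.$$
Since $|\nabla\log f|\le1$, at distance $r$ from $x$ we have $F\le e^rf(x)(\log(\Lambda/f(x))+r)$. Hence the right side is at most $Cf(x)(\varepsilon T+\log T)$.

On the other hand, integrating over the 1-neighbourhood of $[x,y]$ gives
$$\int u(\cdot,x)u(\cdot,y)\ge C^{-1}d(x,y)\,u(x,y).$$
Thus $\int vf\ge C^{-1}Tf(x)$. The lemma follows from Cauchy–Schwarz and $T\ge1/\varepsilon$. ∎

### 2.2. Random translates of $Z$

For $g,z\in G$ define
$$h_g(p)=\sum_{z\in gZ}u(p,z),\qquad f_z(p)=\sum_{g:\,z\in gZ}u(p,go),$$
$$M(p)=\sum_gu(p,go)h_g(p)=\sum_zu(p,z)f_z(p).$$
Define three families of probability measures on $G$:
$$w_p(g)=\frac{u(p,go)h_g(p)}{M(p)},\qquad \pi_{g,p}(z)=\frac{u(p,z)\mathbf 1_{gZ}(z)}{h_g(p)},\qquad \nu_p(z)=\frac{u(p,z)f_z(p)}{M(p)}.$$
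Thus $w_p$ chooses a translate $gZ$, the measure $\pi_{g,p}$ chooses a point of that translate, and $\nu_p$ is the law of the resulting point.

All three families are $G$-equivariant. For fixed $Z$, the terms of the infinite sums decay like $e^{-2\cdot\mathrm{distance}}$, while $\psi$ grows at most linearly. So all sums below converge absolutely. The function $M$ is $G$-invariant and $|\nabla\log M|\le2$, so $\max M\le C\min M$.

Let $a,p,q,r$ range over a subset of $\mathbb H^2$ of diameter at most $D$. We write $\approx$ for equality up to an error that tends to zero with $\varepsilon$, at a computable rate depending only on $S$ and $D$.

**Lemma 2.3.**
$$\sum_g\frac{u(p,go)}{M(p)}|h_g(q)-h_g(p)|\approx0,\qquad \sum_z\frac{u(p,z)}{M(p)}|f_z(q)-f_z(p)|\approx0.$$

*Proof.* We have $h_g(p)=h_1(g^{-1}p)$. Unfolding the integral and applying Lemma 2.2 with $E=Zx_0$ and $x=o$ gives
$$\int_S\sum_gu(\cdot,go)|\nabla h_g|=\int_{\mathbb H^2}u(\cdot,o)|\nabla h_1|\le\varepsilon_1\int_SM.$$
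Fix $p$. For $p',q'\in B(p,D+1)$ put
$$J(p',q')=\sum_g\frac{u(p,go)}{M(p)}|h_g(q')-h_g(p')|.$$
Since $u(p,go)\le e^{D+1}u(p',go)$, the $L^1$ Poincaré inequality on this ball gives $\iint J\le C_D\varepsilon_1$. The nonnegative function $J$ is $C_D$-Lipschitz, so $J(p,q)\approx0$.

The second estimate is proved in the same way, using $f_z(p)=f_1(z^{-1}p)$ and Lemma 2.2 with $E=Z^{-1}o$ and $x=x_0$. ∎

The next lemma says that the law of the chosen point hardly depends on where we stand when choosing the translate.

**Lemma 2.4.** *The measure $\nu^a_p=\sum_gw_a(g)\pi_{g,p}$ satisfies $\|\nu_p^a-\nu_p\|_1\approx0$.*

*Proof.* We have
$$\nu_p^a(z)=\frac{u(p,z)}{M(a)}\sum_{g:\,z\in gZ}u(a,go)\frac{h_g(a)}{h_g(p)}.$$
Replace the last ratio by 1. The $\ell^1$ error is at most $\sum_gu(a,go)|h_g(a)-h_g(p)|/M(a)\approx0$, and the result is $u(p,z)f_z(a)/M(a)$. By the second estimate of Lemma 2.3, this is $\ell^1$-close to $(M(p)/M(a))\nu_p$. Both $\nu_p^a$ and $\nu_p$ have mass one, so $M(p)/M(a)\approx1$. ∎

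Let $m_p$ be the visual probability measure on $\partial\mathbb H^2$, and let $\mathrm{or}\in\{0,\pm1\}$ be the orientation cocycle of this circle. Put
$$\Omega(p,q,r)=\int\mathrm{or}\;dm_p\,dm_q\,dm_r.$$
This is an alternating $H$-invariant cocycle. It is bounded by 1 and changes sign under reflections.

**Lemma 2.5.** $\displaystyle\sum_gw_a(g)\,\delta\psi(\pi_{g,p},\pi_{g,q},\pi_{g,r})\approx\Omega(p,q,r).$

*Proof.* Use Klein coordinates $k(\cdot)$ centred at $p$. The hyperbolic law of cosines gives
$$\frac{h_g(p')}{h_g(p)}=\int K_{p'}\,d\pi_{g,p},\qquad K_{p'}(k)=\frac{u(p,p')}{1-k(p')\cdot k}.$$
On the unit circle $K_{p'}$ is the Poisson kernel, so $\int K_{p'}\,dm_p=1$. Since $w_a\le C_Dw_p$, Lemma 2.3 shows that
$$\sum_gw_a(g)\Big|\int F\,d\pi_{g,p}-\int F\,dm_p\Big|\approx0$$
for $F=K_{p'}$ with $d(p,p')\le1$.

Difference quotients of $1/(1-x\cdot k)$ at $x=0$ approximate every monomial in $k$, uniformly on the closed disc. Polynomials in turn approximate Lipschitz functions at an explicit rate. Hence the $w_a$-average of the Wasserstein distance from $\pi_{g,p}$ to $m_p$ is $\approx0$. The same holds for $q$ and $r$. We may use a single Klein disc for all three, since the changes of coordinates are $C_D$-bi-Lipschitz.

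Fix a small $\zeta>0$ and use Euclidean distance in this disc. Consider three points that are $\zeta$-far from each other and from $go$, and within $\zeta^2/100$ of the unit circle. By the intersecting chords theorem, the ray from $go$ through any one of them meets the circle within $\zeta/50$ of that point. So their cyclic order as seen from $go$ is that of the nearest points on the circle.

The excluded triples have $m_p\times m_q\times m_r$-measure at most $C_D\zeta$, uniformly in $go$. On $gZ$, the cocycle $\delta\psi$ is within $\varepsilon$ of the orientation as seen from $go$. Taking first $\zeta$ and then $\varepsilon$ small proves the lemma. ∎

### 2.3. Proof of Theorem 2.1

**Step 1: a bounded primitive.** Put $\Psi(p,q)=\psi(\nu_p,\nu_q)$, a continuous, $G$-invariant, antisymmetric function. Define
$$X_a(p,q)=\sum_gw_a(g)\,\psi(\pi_{g,p},\pi_{g,q})-\psi(\nu^a_p,\nu^a_q).$$
Apply (2) to the quadrilateral $(\pi_{g,p},\pi_{g,q},\pi_{g',p},\pi_{g',q})$, and average over independent $g,g'$ with law $w_a$. The average of the four-term sum is $2X_a(p,q)$. Therefore
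$$|X_a(p,q)|\le1. \tag{3}$$
By Lemmas 2.4 and 2.5, $\delta X_a\approx\Omega-\delta\Psi$. Set
$$Y_a(p,q)=\Omega(a,p,q)-X_a(p,q).$$
This is a bounded $G$-invariant function of $(a,p,q)$, antisymmetric in $p,q$. Since $\Omega$ is a cocycle,
$$Y_a(p,q)+Y_a(q,r)+Y_a(r,p)\approx\delta\Psi(p,q,r). \tag{4}$$
Let $\sigma$ be the sign of $\Omega(a,p,q)$. By (3),
$$|Y_a(p,q)|\le\sigma Y_a(p,q)+2\big(1-|\Omega(a,p,q)|\big). \tag{5}$$

**Step 2: averaging.** For a continuous $G$-invariant function $F$ of several points, put
$$\langle F\rangle(p_1,\dots,p_j)=\int_{G\backslash H}F(hp_1,\dots,hp_j)\,dh,$$
where $dh$ is the invariant probability measure. This exists because $G\backslash H$ is compact, and it is $H$-invariant.

Any two points are exchanged by a half-turn, so $\langle\Psi\rangle=0$. Also $\langle Y\rangle_a(a,p)=b(d(a,p))$ for a bounded function $b$. Averaging (4) with $r=a$ therefore gives
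$$\langle Y\rangle_a(p,q)\approx b(d(a,q))-b(d(a,p)). \tag{6}$$

Choose $y$ uniformly in a compact fundamental polygon. Then choose $a,p,q,r$ independently and uniformly in $B(y,L)$, so that $D=2L$. Expectations of $G$-invariant functions are unchanged by $\langle\cdot\rangle$. A reflection fixing $y$ preserves the conditional law of the points and all their distances, but reverses $\sigma$. So (6) gives
$$\mathbb E[\sigma Y_a(p,q)]=\mathbb E[\sigma\langle Y\rangle_a(p,q)]\approx0.$$
By (4) and (5),
$$\mathbb E|\delta\Psi(p,q,r)|\le6\,\mathbb E\big(1-|\Omega(a,p,q)|\big)+\mathrm{err}(L,\varepsilon), \tag{7}$$
where $\mathrm{err}(L,\varepsilon)\to0$ as $\varepsilon\to0$ with $L$ fixed.

As $L\to\infty$, the points $a,p,q$ converge in law to independent uniform boundary points, as seen from $y$. Their visual measures converge to the corresponding point masses. Thus $\mathbb E|\Omega|\to1$. By choosing first $L$ and then $\varepsilon$, we can make (7) as small as we like.

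**Step 3: returning to $G$.** Fix a point $p_0$. Choose $D_0\ge1$ so that $d(xp_0,y)\le D_0$ for all $x$ of length at most $m$ and all $y$ in the fundamental polygon. For $L\ge2D_0$, let $\mu_x$ be the average of $\nu_p$ over $p\in B(xp_0,L-D_0)$. Then $\mu_x=x\mu_1$. Put $\psi'(x,x')=\psi(\mu_x,\mu_{x'})$.

Apply (2) to $(x,\mu_x,\mu_{x'},x')$. Since $\psi(x,\mu_x)=\psi(x',\mu_{x'})$, we get $|\psi'-\psi|\le2$.

If $x$ has length at most $m$, then $B(xp_0,L-D_0)$ lies in $B(y,L)$ and occupies a proportion of it bounded below independently of $L$. So on triples of elements of length at most $m$,
$$|\delta\psi'|\le C_m\,\mathbb E|\delta\Psi|.$$
Choose $L$ and then $\varepsilon$ to make this at most $1/m$.

Let $\omega$ be the homomorphism that agrees with $\psi'(1,\cdot)$ on the standard generators. By antisymmetry and invariance, it also agrees on their inverses. Telescoping along a word of length at most $m$ gives $|\psi'(1,x)-\omega(x)|\le1$, and hence $|\psi(1,x)-\omega(x)|\le3$.

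The first term of (7) is an explicit integral depending only on $L$, and the second has a computable bound. So $L$ and $\varepsilon$ can be computed. ∎

## 3. The linear program and its dual

This section uses the standard relation between scl, filling norms and quasimorphisms [Ba, C1].

Fix nontrivial elements $g_1,\dots,g_k\in G$ that are not proper powers, with none conjugate to another or to the inverse of another. Represent $g_i$ by an edge loop of length $\ell_i$ in $\mathcal T$. Let $\gamma:\Gamma\to S$ be the disjoint union of these oriented loops. Put
$$c_t=\sum t_ig_i,\qquad Q=\{t\in\mathbb R_{\ge0}^k: c_t\text{ is null-homologous}\},$$
$$|t|=\sum t_i\ell_i,\qquad \Phi(t)=4\operatorname{scl}(c_t)+|t|.$$

Let $V$ be the set of pairs $(v,p)$, where $v$ is a vertex of $\Gamma$ and $p\in\mathbb H^2$ lies over $\gamma(v)$. We call $p$ the *position* of the pair. The group $G$ acts freely on $V$ with finitely many orbits.

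Let $\mathcal C_j$ be the space of finite alternating real $j$-chains on $V$, modulo $G$. As $G$ is torsion-free, $\mathcal C_j$ has a basis indexed by the orbits of $(j+1)$-element subsets. Give it the $\ell^1$ norm. Each oriented edge of $\Gamma$ lifts to an element of $\mathcal C_1$. Let $b_i$ be the sum of the edges of the $i$th loop, and put $b(t)=\sum t_ib_i$.

**Lemma 3.1.** *Let $t\in Q$ be rational and nonzero. If $\beta\in\mathcal C_2$ and $\partial\beta=b(t)$, then $\|\beta\|_1\ge\Phi(t)$. If equality holds for some $\beta$, then $c_t$ has an extremal surface.*

*Proof.* Among solutions supported in a given finite set, the minimum norm is attained by a rational one. So assume that $n\beta$ is integral. Take its $n\|\beta\|_1$ oriented triangles and glue cancelling sides in pairs. Mapping them to geodesic triangles gives an admissible surface of degree $n$ with $n|t|$ boundary edges.

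Discard closed components. There are no discs, since the boundary loops are essential. If the resulting surface $\Sigma$ has $I$ interior vertices, then its number of triangles is
$$n|t|-2\chi(\Sigma)+2I\ge n\Phi(t).$$
Both assertions follow. ∎

**Lemma 3.2.** *There is a computable $m$, depending only on $\gamma$, with the following property. For each nonzero rational $t\in Q$ there is a unit cochain $\psi$ on $V$ such that:*

1. $\psi(b(t))\ge\Phi(t)$;
2. *for no $v\in V$ is the function $x\mapsto\psi(v,xv)$ within 3 of a homomorphism on the elements of length at most $m$.*

*Proof.* Triangulating an admissible surface shows that $b(t)\in\partial\mathcal C_2$. Apply Hahn–Banach to the quotient seminorm on $\partial\mathcal C_2$, and extend the functional linearly to $\mathcal C_1$. By Lemma 3.1, this gives a unit cochain satisfying the first assertion.

The functions $q_v(x)=\psi(v,xv)$ are quasimorphisms of defect at most 1, and by (2) they differ from each other by at most 2. So they have a common homogenization $\varphi$, with $|\varphi-q_v|\le1$. Applying (2) to a long lift of the $i$th loop gives $\varphi(g_i)\ge\psi(b_i)-\ell_i$. Hence
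$$\varphi(c_t)\ge4\operatorname{scl}(c_t).$$

We bound the right side using the construction of Barge–Ghys [BG]. The closed geodesics of the $g_i$ have distinct images, so we can construct a smooth 1-form $\xi$ with integral $\ell_i$ over the $i$th one. By Stokes' theorem, $x\mapsto\int_{[p_0,xp_0]}\xi$ is a quasimorphism of defect at most $\pi\|d\xi\|_\infty$. Its homogenization has at most twice this defect and takes the value $|t|$ on $c_t$. Bavard's inequality $|\phi(c)|\le2\,\mathrm{defect}(\phi)\operatorname{scl}(c)$, valid for homogeneous quasimorphisms $\phi$, now gives
$$\operatorname{scl}(c_t)\ge\eta|t|\quad\text{on }Q$$
for a computable $\eta>0$.

Choose an integer $N>1/\eta$, and let $m$ bound the lengths of the $g_i^N$. Suppose that $|q_v-\omega|\le3$ on these elements for a homomorphism $\omega$. Then $|\varphi(g_i)-\omega(g_i)|\le4/N$. Since $\omega(c_t)=0$, we get $\varphi(c_t)\le4|t|/N<4\eta|t|$, a contradiction. ∎

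## 4. A standard form for admissible surfaces

In Sections 4 and 5, $t\in Q$ is rational with $|t|=1$. An admissible surface of degree $n$ then has $n$ boundary edges. Their endpoints are its *marked points*.

A *diagram* is an admissible surface assembled from two kinds of oriented pieces.

- A *tile* is a copy of a triangle of $\mathcal T$, with either orientation.
- A *collar* is an annulus. Its outer boundary is a component of $\partial\Sigma$, and its inner boundary is a parallel copy divided into sides. It maps to $S$ through its outer boundary.

All sides of tiles and all inner sides of collars are glued in pairs, compatibly with the orientations and the maps to $S$. The *edges* and *vertices* of the diagram are the images of these sides and their endpoints. The *depth* of a vertex is the least number of edges in a path from it to a collar.

A diagram is *standard* if it has no closed components and the complement $\Sigma^\circ$ of the closed collars maps to $S$ by a local homeomorphism. The moves in the next proof are classical; related normal forms appear in [E, FM, M].

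**Lemma 4.1.** *Every admissible surface can be replaced by a standard diagram of the same degree without increasing $-\chi^-$.*

*Proof.* Make the map transverse to the cell structure dual to $\mathcal T$. The preimage of the dual graph consists of circles and a trivalent graph with ends on $\partial\Sigma$. The trivalent vertices specify tiles, and the arcs specify a side pairing. The resulting diagram is a regular neighbourhood of the union of this graph and $\partial\Sigma$, with its new boundary circles capped off. It arises from $\Sigma$ by cutting along circles, capping, and discarding closed components. None of these operations increases $-\chi^-$.

We use one move. Let $e,e'$ be distinct edges that leave a vertex $v$ and lie over the same oriented edge of $\mathcal T$. Let $w,w'$ be their other ends. To *swap* them, cut both open and glue the left side of each to the right side of the other. This splits $v$ in two.

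- If $w\ne w'$, these two vertices merge and the surface is unchanged up to homeomorphism.
- If $w=w'$, the move is a compression along $e\cup e'$, and $\chi$ increases by 2.

In neither case does $-\chi^-$ increase.

Among diagrams of the given degree that satisfy the required bound on $-\chi^-$, consider those with the fewest tiles. They have no closed components. They also have no adjacent tiles of opposite orientations. Indeed, such tiles lie over the same triangle, and at most two swaps glue them into a sphere, which can be discarded. So at a vertex $v$ of positive depth the map is a branched cover, of some local degree $d_v\ge1$.

Among these diagrams, minimize first $-\chi$ and then
$$P=\sum_{\operatorname{depth}(v)>0}(d_v-1)\operatorname{depth}(v).$$
Suppose that $d_v\ge2$. Let $e$ join $v$ to a vertex $w$ of smaller depth, and swap $e$ with another edge $e'$ at $v$ that has the same image. Minimality of $-\chi$ forces $w\ne w'$.

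Both halves of $v$ are adjacent to the merged vertex, whose depth is at most $\operatorname{depth}(v)-1$. So no depth increases. The total branching $\sum(d-1)$ at the two halves of $v$ is one less than it was at $v$. The merged vertex either lies on a collar, or carries the branching of $w$ and $w'$ plus one. Hence $P$ decreases, a contradiction. ∎

For a standard diagram of degree $n$, define its *excess*
$$s=-2\chi(\Sigma)-4n\operatorname{scl}(c_t)\ge0,\qquad\text{so that}\qquad n-2\chi(\Sigma)=n\Phi(t)+s. \tag{8}$$
By Lemma 4.1, there are standard diagrams with $s/n\to0$. Let $N_r$ be the number of vertices of depth at least $r$. A vertex of positive depth has the same valence as its image in $\mathcal T$, so its valence is bounded.

**Lemma 4.2.** *There is $\theta<1$ such that $N_r\le C(\theta^rn+s)$ for all $r\ge1$.*

*Proof.* Suppose that there are $f$ tiles, of total area $\mathcal A$, and $I$ vertices. At most $n$ vertices lie on collars, and all others have angle $2\pi$. So $\pi f-\mathcal A\ge2\pi(I-n)$. Since $\chi(\Sigma)=I-f/2-n/2$, this gives $\mathcal A\le\pi(n-2\chi(\Sigma))$. By (1) and (8), $N_1\le C(n+s)$.

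Let $W\subset\Sigma^\circ$ be the union of the dual cells of the vertices of depth at least $r$. It is a compact subsurface. Its boundary consists of $L\le C(N_r-N_{r+1})$ dual edges, each made of two geodesic segments. Gauss–Bonnet gives
$$\chi(W)\le-C^{-1}N_r+L.$$
The complement of $W$ has at most $L$ disc components, and $\operatorname{scl}(\partial W)\le CL$ by (1). The triangle inequality for scl now gives
$$2n\operatorname{scl}(c_t)\le-\chi^-(\Sigma\setminus\operatorname{int}W)+2\operatorname{scl}(\partial W)\le-\chi(\Sigma)+\chi(W)+CL.$$
Therefore $N_r\le C(N_r-N_{r+1})+Cs$. Equivalently, $N_{r+1}\le(1-1/C)N_r+s$. Now iterate. ∎

## 5. Nearly optimal surfaces are shallow

**Proposition 5.1.** *There is a computable integer $R$, depending on $\gamma$ but not on $t$, such that $N_{R+1}/n\to0$ along every sequence of standard diagrams for $c_t$ with $s/n\to0$.*

Take $m$ and $\psi$ from Lemma 3.2, and then $\varepsilon$ from Theorem 2.1. Note that $\varepsilon$ does not depend on $t$.

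A *tripod* in $\Sigma$ consists of three arcs from an interior point to marked points, embedded and disjoint except at their ends. Lifting its image to $\mathbb H^2$ gives a triple in $V$, well defined up to $G$. Order the triple counterclockwise using the orientation of $\Sigma$ at the centre. Call the tripod *wasteful* if its three elements are distinct and $\delta\psi\le1-\varepsilon$ on the triple.

**Lemma 5.2.** *If a standard diagram contains $N$ wasteful tripods that are disjoint except at marked points, then $s\ge\varepsilon N$.*

*Proof.* Thicken the tripods to triangles with vertices at marked points, and cut along their sides. Every side of every resulting piece determines an element of $V^2/G$, on which we evaluate $\psi$. The cuts cancel in pairs, so the total is $n\psi(b(t))\ge n\Phi(t)$.

No piece is a monogon, because each side has distinct endpoints in $V$. A piece with $j$ sides and Euler characteristic $\chi$ is therefore either a bigon or a union of $j-2\chi$ triangles with no new vertices. In both cases it contributes at most $j-2\chi$. Each of the $N$ thickened tripods falls short of this bound by at least $\varepsilon$.

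Cutting along an arc preserves the sum of the numbers $j-2\chi$, so that sum is $n-2\chi(\Sigma)$. By (8), $n\Phi(t)\le n\Phi(t)+s-\varepsilon N$. ∎

*Proof of Proposition 5.1.* Give $\Sigma^\circ$ the pulled-back hyperbolic metric. Extend depth to a function $\rho$ on $\Sigma$, affine on tiles in fixed smooth barycentric coordinates and zero on collars. Let $A\ge1$, depending only on $\mathcal T$, bound the diameters of tiles and the Lipschitz constant of $\rho$ on each tile. For integers $r\ge1$,
$$C^{-1}N_{r+1}\le\operatorname{area}\{\rho\ge r\}\le CN_r. \tag{9}$$

Put $\kappa=\varepsilon/4$. We take $R$ so large that the inequalities marked $(*)$ below hold. They involve only $\varepsilon$, $A$ and $|V/G|$, so $R$ is computable and independent of $t$.

Suppose that the conclusion fails. By (9), after passing to a subsequence, there is $\alpha>0$ with $\operatorname{area}\{\rho\ge R\}\ge\alpha n$. By Lemma 4.2, there is $R'$ with $\operatorname{area}\{\rho\ge R'\}\le\alpha n/4$ for all late terms of the sequence. Put $T_1=\lceil AR'/\kappa\rceil$.

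By residual finiteness, $S$ has a finite cover $S'$ of injectivity radius greater than $2T_1+A$. Replace each diagram by its pullback to $S'$. This multiplies $n$, $s$ and all the areas by the same factor, and the map to $S$ now factors through $S'$.

**Step 1: stopping geodesics.** Consider a unit vector based in $\{\rho\ge R\}$. Its geodesic continues as long as $\rho>0$. Stop it at the first time $\tau$ at which $\rho\le\kappa\tau/A$. Then $\tau\ge R/(2A)$, and up to time $\tau$ we have
$$\rho\ge\kappa R/(2A^2)\ge2. \tag{$*$}$$

If $\tau>T_1$, the geodesic lies in $\{\rho\ge R'\}$ at time $T_1$. Where it is defined, the time-$T_1$ geodesic flow is injective and preserves Liouville measure. Normalize this measure so that each circle of directions has mass one. Then the vectors with $\tau>T_1$ have measure at most $\alpha n/4$.

Call a point of $\{\rho\ge R\}$ *good* if at least half its directions have $\tau\le T_1$. The good points have area at least $\alpha n/2$.

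**Step 2: every good point $y$ is the centre of a wasteful tripod.** We have $R/(2A)\ge3$ and $\sum_{T\ge3}T^{-2}<1/2$. So there is an integer $T\in[R/(2A),T_1]$ such that a proportion at least $T^{-2}$ of the directions at $y$ have $\lceil\tau\rceil=T$. Among these choose at least $T^{-2}e^{(1-2\kappa)T}$ directions whose pairwise angles are at least $e^{-(1-2\kappa)T}$.

For each chosen direction, form a *leg* as follows.

1. Follow the geodesic until time $\tau$.
2. Move within the current tile to a vertex of least depth. This depth is at most $\kappa T/A$.
3. Follow a shortest edge path to a collar.
4. Cross the collar radially to a marked point. Use one fixed radial segment for each vertex of depth zero.

The image in $S$ of the part after time $\tau$ has length at most $\kappa T+A$.

Lift the images of all the legs to $\mathbb H^2$, starting at a common point $o$. Each lift stays within angle
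$$\arcsin\frac{\sinh(\kappa T+A)}{\sinh(T-1)}<\tfrac13e^{-(1-2\kappa)T} \tag{$*$}$$
of its initial direction. So the lifts lie in disjoint sectors, and their endpoints have the same cyclic order as their initial directions.

Put $T'=(1+\kappa)T+A$. The lifts lie in the closed ball $B(o,T')$, which embeds in $S'$. Hence the legs are disjoint in $\Sigma$ except at $y$. Erasing loops makes each leg embedded without changing its endpoint in $V$.

Keep only the legs that end in a most frequently occurring orbit $Gv\subset V$, and write their endpoints as $Zv$ with $Z\subset G$. We have
$$T'\ge\frac1\varepsilon,\qquad (1-\kappa)T-A-1\ge\frac{T'}2,\qquad |Z|\ge\frac{e^{(1-2\kappa)T}}{T^2\,|V/G|}\ge e^{(1-\varepsilon)T'}. \tag{$*$}$$
The last inequality holds for large $T$ because $(1-4\kappa)(1+\kappa)\le1-3\kappa$.

Thus $Z$ satisfies the geometric hypotheses of Theorem 2.1, with radius $T'$ and with $x_0$ the position of $v$. Consider the unit cochain $(x,x')\mapsto\pm\psi(xv,x'v)$, where the sign records whether $\Sigma\to S$ preserves orientation at $y$. By Lemma 3.2, the conclusion of Theorem 2.1 fails for this cochain. So some three legs form a wasteful tripod.

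**Step 3: many disjoint tripods.** At least $C^{-1}\alpha n$ tiles contain a good point. Choose one tripod for each such tile.

The graph spanned by the vertices of positive depth has bounded valence. Outside the collars, a tripod lies in the open stars of vertices that are within distance $CT_1$, in this graph, of its central tile. So each tripod meets at most $C_{T_1}$ others in $\Sigma^\circ$. We can therefore select at least $\alpha n/C_{T_1}$ tripods that are disjoint in $\Sigma^\circ$.

Several selected legs may arrive at the same vertex of depth zero. They arrive along different edges and leave along the same radial segment. So they can be pushed apart to meet only at the marked point.

Lemma 5.2 now gives $s/n\ge\varepsilon\alpha/C_{T_1}$. Since $\alpha$ and $T_1$ are fixed along the sequence, this contradicts $s/n\to0$. ∎

## 6. Proof of the main theorem

Put $K=2\big(A(R+1)+\operatorname{diam}S\big)+A$. Let $\mathcal C_2^K\subset\mathcal C_2$ be spanned by the triples whose positions have diameter at most $K$. This space is finite-dimensional.

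**Lemma 6.1.** *Let $t\in Q$ be rational with $|t|=1$. A standard diagram of degree $n$ gives a chain $\beta\in\mathcal C_2^K$ with*
$$\partial\beta=nb(t),\qquad\|\beta\|_1\le n\Phi(t)+s+2N_{R+1}.$$

*Proof.* Cut the collars into squares along radial edges, and cut each square into two triangles. With the tiles, this triangulates $\Sigma$. If there are $I$ interior vertices, there are $n-2\chi(\Sigma)+2I$ triangles.

At each vertex of depth between 1 and $R$, choose an edge to a vertex of smaller depth. At each vertex of depth zero, choose a radial edge. These $j=I-N_{R+1}$ edges form a forest whose trees are rooted at marked points.

Label the vertices of the cover $\Sigma\times_S\mathbb H^2$ equivariantly by elements of $V$. A lifted marked point is already an element of $V$. A vertex of the lifted forest receives the label of its root. Every other vertex receives a label whose position is within $\operatorname{diam}S$ of its image. The labelled triangles define a chain $\beta\in\mathcal C_2^K$ with boundary $nb(t)$.

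Triangles with a repeated label vanish in $\mathcal C_2$. By (8), it suffices to show that there are at least $2j$ of them.

Call an edge *degenerate* if its lifts have equal labels at their two ends. No boundary edge is degenerate. A triangle has zero, one or three degenerate sides. Let $e$ count the degenerate edges, and let $f_1,f_3$ count the triangles of the last two kinds. Then $2e=f_1+3f_3$, so $f_1+f_3=2(e-f_3)$.

Consider the subcomplex consisting of all $v$ vertices, the $e$ degenerate edges and the $f_3$ totally degenerate triangles. It has no second homology, because every component of $\Sigma$ has boundary. It contains the forest, so it has at most $v-j$ components. Hence $v-e+f_3\le v-j$. This gives $f_1+f_3\ge2j$. ∎

*Proof of Theorem A.* Consider the finite rational linear program
$$\Phi_K(t)=\min\{\|\beta\|_1:\ \beta\in\mathcal C_2^K,\ \partial\beta=b(t)\}.$$
Let $t\in Q$ be rational with $|t|=1$. Lemma 3.1 gives $\Phi_K(t)\ge\Phi(t)$. Choose standard diagrams with $s/n\to0$. Proposition 5.1 and Lemma 6.1 give $\Phi_K(t)\le\Phi(t)$.

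The number $K$ does not depend on $t$. The optimal value of a finite rational linear program is a piecewise rational linear function of its right-hand side, on the polyhedral cone where the program is feasible. By homogeneity and continuity,
$$\operatorname{scl}(c_t)=\tfrac14\big(\Phi_K(t)-|t|\big)\qquad\text{for all }t\in Q.$$

Every finite-dimensional rational subspace of $B_1^H(G)$ lies in the span of a family $g_1,\dots,g_k$ as in Section 3. It is covered by the $2^k$ cones obtained by replacing some of the $g_i$ by their inverses. This proves part 1.

The minimum defining $\Phi_K(t)$ is attained, so Lemma 3.1 proves part 2.

For part 3, conjugacy and roots are computable in $G$, so any null-homologous rational chain can be put in the form $c_t$. Compute in turn $m$ (Lemma 3.2), $\varepsilon$ (Theorem 2.1), $R$ (Proposition 5.1) and $K$. List a finite set of triples containing every orbit of diameter at most $K$, and solve the linear program on that set. By Lemma 3.1, including extra triples does not change its value. ∎

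*Proof of Corollary B.* The orbifold group $G'$ contains a closed orientable hyperbolic surface group $G$ with some finite index $d$. Taking full preimages of loops defines a rational linear map $c\mapsto\hat c$ from $B_1^H(G')$ to $B_1^H(G)$. Pulling back and projecting admissible surfaces gives the standard formula [C1, Proposition 2.80]
$$\operatorname{scl}_G(\hat c)=d\cdot\operatorname{scl}_{G'}(c).$$
An extremal surface for $\hat c$ projects to an extremal surface for the class $dc$. All three statements now follow from Theorem A. ∎
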